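\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{assum}[thm]{Assumption}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\newtheorem{rem}[thm]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{{\rm d}}

\title{Kolmogorov's test and differential Harnack inequalities for symmetric Markov processes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove an exact integral test for the upper rate functions of symmetric diffusion processes with Gaussian or sub-Gaussian heat kernel estimates, and of symmetric jump processes of Brownian type. We also find the order of the crossing probability. The constants in the exponents of the upper and lower heat kernel bounds need not agree. For diffusions, the same method gives sharp two-sided bounds on the logarithmic time derivative of the heat kernel. These imply the Li--Yau inequality, the $L^1$ gradient estimate and the logarithmic Sobolev inequality for heat kernel measures on noncompact Lie groups of polynomial growth, in particular on all Carnot groups.
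\end{abstract}

\section{Introduction}
Rate functions measure how far a Markov process is from its starting point at all large times or at all small times. This paper identifies the \emph{upper rate functions} of a wide class of symmetric Markov processes, and establishes the off-diagonal regularity on which the answer depends.

Let $\{X_t\}$ be Brownian motion on $\R^d$ started at the origin, and let $\psi(t)=\sqrt t\,\rho(t)$ with $\rho$ increasing to infinity. Kolmogorov's test (see \cite{Pe,IM}) states that
$$P\left(|X_t|<\psi(t)\text{ for all large }t\right)=1\text{ or }0$$
according as
\begin{equation}\label{eq:kol}
\int^{\infty}\rho(t)^d e^{-\rho(t)^2/2}\,\frac{\dd t}{t}<\infty\text{ or }=\infty.
\end{equation}
In the first case $\psi$ is called an upper rate function. For $d=1$ and regular $\rho$, Strassen \cite{St} showed that the probability of crossing $\psi$ after time $T$ is asymptotic to a multiple of the tail of this integral. The counterparts for lower rate functions are the theorems of Dvoretzky--Erd\H{o}s and Wichura, which are reviewed in \cite{S}.

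For jump processes with stable-like heat kernel estimates, Shiozawa and Wang \cite{SW17} obtained integral tests for both kinds of rate functions. Shiozawa \cite{S} then found the order of the crossing probability for lower rate functions. In that setting the heat kernel is known up to a constant factor. This is not so for diffusions with measurable coefficients, for Brownian motions on fractals, or for jump processes with light tails, where the two bounds have different constants in the exponent. At the relevant distance they differ by a power of $\log t$, whereas \eqref{eq:kol} is sensitive to a factor $\log\log t$. The known results for these classes are laws of the iterated logarithm, in general with an unidentified constant \cite{BP,BK,GK,SW19,BKKL}. There are also Wiener-type criteria for general space-time domains under Gaussian bounds. The one in \cite{TU} is expressed through balayage potentials, and those in \cite{JKL} through capacities and Gaussian exponents.

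We show that, under such non-matching bounds, $\psi$ is an upper rate function exactly when
$$\int^{\infty}P_x\left(d(X_t,x)\geq\psi(t)\right)N(t,\psi(t))\,\frac{\dd t}{t}<\infty$$
(Theorems \ref{thm:diff} and \ref{thm:jump}). Here $N(t,r)$ is the explicit exponent in the heat kernel estimate, equal to $r^2/t$ in the Gaussian case. For diffusions we also prove that
\begin{equation}\label{eq:intro}
cN(t,d(x,y))-C\leq t\,\partial_t\log p(t,x,y)\leq C\left(1+N(t,d(x,y))\right)
\end{equation}
(Theorem \ref{thm:LY}). The classical bounds on $\partial_tp$ \cite{Da} lose a constant in the exponent, so they cannot be divided by $p$. Estimates for $\partial_t\log p$ go back to Li and Yau \cite{LY} and are usually derived from curvature conditions, as in \cite{BG}; see also the recent preprint \cite{LYD} on Li--Yau inequalities in Dirichlet spaces. We assume neither curvature bounds nor smoothness.

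One consequence of \eqref{eq:intro} is the gradient estimate $|\nabla P_tf|\leq CP_t|\nabla f|$ on every Carnot group (Theorem \ref{thm:lie}). It was proved for the Heisenberg group by H.-Q.\ Li \cite{Li} (see also \cite{BBBC}) and for H-type groups by Eldredge \cite{El}. Melcher \cite{Me} proved the weaker $L^q$ versions, $q>1$, on nilpotent groups. To our knowledge the case $q=1$, and the logarithmic Sobolev inequality it implies, were known only for special classes of groups, and were open for general Carnot groups.

Our approach starts from a simple observation. If $u\geq0$ is caloric in a ball, the parabolic Harnack inequality says that $u(t,\cdot)-c\,u(t-s,\cdot)$ is nonnegative in a smaller ball. This difference is again caloric, so the step can be repeated. Subtracting a time shift is a classical way to show that minimal ancient solutions are exponential in time \cite{KT}. We localize it and count how many steps fit into a given distance. This exhibits an explicit convolution factor in exit time distributions and heat kernels. In one dimension such factors are provided by the spectral decomposition of hitting times \cite{Ke}.

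Section \ref{sec:res} contains the assumptions and results, and Section \ref{sec:ex} the examples. Section \ref{sec:exit} studies exit time distributions. The integral tests are proved in Section \ref{sec:test}, and \eqref{eq:intro} in Section \ref{sec:LY}. Appendix \ref{sec:lie} treats Lie groups.

We use $c$, $C$ and $K$ for positive constants whose values can change between occurrences. The notation $f\asymp g$ means $cg\leq f\leq Cg$.

\section{Results}\label{sec:res}
Let $(M,d)$ be a locally compact separable metric space with a Radon measure $m$ of full support. Write $B(x,r)$ for the open ball and put $V(x,r)=m(B(x,r))$. Let ${\bf M}=(\{X_t\},\{P_x\}_{x\in M})$ be a conservative $m$-symmetric Hunt process generated by a regular Dirichlet form. We suppose that it has a jointly continuous heat kernel $p(t,x,y)$ for every starting point. Put
$$\tau_{x,r}=\inf\{t\geq0\mid d(X_t,x)\geq r\}.$$

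\begin{assum}\label{as:vol}
$M$ is unbounded and geodesic, balls are relatively compact, and $V(x,2r)\leq CV(x,r)$ for all $x\in M$ and $r>0$.
\end{assum}

Fix $\beta\geq2$ and a positive function $\phi$ on $(0,\infty)$ such that
$$(R/r)^2\leq\phi(R)/\phi(r)\leq(R/r)^\beta\quad(0<r<R).$$
For $t,r>0$ let $N(t,r)$ be the unique $N>0$ with $N\phi(r/N)=t$, and put $N(t,0)=0$. If $\phi(r)=r^\beta$, then $N(t,r)=(r^\beta/t)^{1/(\beta-1)}$. In general $N(t,r)\geq1$ if and only if $\phi(r)\geq t$, and for $b\geq1$,
\begin{equation}\label{eq:N}
N(t,r)\leq N(t/b,r)\leq bN(t,r),\qquad bN(t,r)\leq N(t,br)\leq b^2N(t,r).
\end{equation}

\begin{assum}[diffusion case]\label{as:diff}
${\bf M}$ has continuous paths, and for all $t>0$ and $x,y\in M$,
\begin{equation}\label{eq:hk}
\frac{c\,e^{-CN(t,d(x,y))}}{V(x,\phi^{-1}(t))}\leq p(t,x,y)\leq\frac{C\,e^{-cN(t,d(x,y))}}{V(x,\phi^{-1}(t))}.
\end{equation}
\end{assum}

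Assumptions \ref{as:vol} and \ref{as:diff} imply the standard exit time estimates, the parabolic Harnack inequality and H\"older continuity \cite{HS,BGK}. We use these in the following form. There are $c_0,\eta,\alpha\in(0,1)$ such that for all $x\in M$ and $r>0$:
\begin{enumerate}
\item[(H1)] $P_x(\tau_{x,r}\leq\eta\phi(r))\leq1/2$ and $E_x[\tau_{x,r}]\leq C\phi(r)$.
\item[(H2)] For each $A\geq1$, $p(\phi(r),x,y)\geq c_A/V(x,r)$ whenever $d(x,y)\leq Ar$.
\item[(H3)] If $f\geq0$ is a bounded Borel function on $\R\times M$, then $u(t,z)=E_z[f(t-\tau_{x,r},X_{\tau_{x,r}})]$ satisfies, for all $t\in\R$,
\begin{gather*}
u(t,x)\geq c_0u(t-s,x)\quad(\phi(r)\leq s\leq2\phi(r)),\\
|u(t,z)-u(t,x)|\leq C\|f\|_\infty(d(x,z)/r)^\alpha\quad(z\in M).
\end{gather*}
\end{enumerate}
The first inequality in (H3) follows from any version of the Harnack inequality, applied a bounded number of times in smaller cylinders.

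\begin{assum}[jump case]\label{as:jump}
{\rm (H1)--(H3)} hold for $r\geq1$. Moreover, ${\bf M}$ has a L\'evy system with jump intensity $J(x,\dd y)$ such that, for some $\delta>0$,
$$J(x,B(x,r)^c)\leq\frac{C}{r^\delta\phi(r)}\quad(x\in M,\ r\geq1).$$
\end{assum}

\subsection{Upper rate functions}
Call a function $\psi$ on a subinterval of $(0,\infty)$ \emph{admissible} if $\psi\geq\phi^{-1}$ and $t^{-\varepsilon}\psi(t)$ is nondecreasing for some $\varepsilon\in(0,1)$. For $[a,b]$ in its domain, define
\begin{align*}
q_\psi(a,b;x)&=P_x\left(\tau_{x,\psi(t)}\leq t\text{ for some }t\in[a,b]\right),\\
I_\psi(a,b;x)&=\int_a^bP_x\left(d(X_t,x)\geq\psi(t)\right)N(t,\psi(t))\,\frac{\dd t}{t}.
\end{align*}
Thus $q_\psi$ is the probability that the maximal displacement reaches $\psi$ during $[a,b]$.

\begin{thm}\label{thm:diff}
Suppose that Assumptions \ref{as:vol} and \ref{as:diff} hold. Let $\psi$ be admissible and $x\in M$.
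\begin{enumerate}
\item[{\rm (i)}] With constants depending only on $\varepsilon$ and the assumptions,
\begin{equation}\label{eq:main}
q_\psi(a,b;x)\asymp\min\left\{1,\ P_x(\tau_{x,\psi(a)}\leq a)+I_\psi(a,b;x)\right\}.
\end{equation}
\item[{\rm (ii)}] If $\psi$ is defined on $[a,\infty)$, then
$$P_x\left(d(X_t,x)<\psi(t)\text{ for all large }t\right)=1\text{ or }0$$
according as $I_\psi(a,\infty;x)<\infty$ or $=\infty$.
\item[{\rm (iii)}] If $\psi$ is defined on $(0,b]$, then
$$P_x\left(d(X_t,x)<\psi(t)\text{ for all small }t>0\right)=1\text{ or }0$$
according as $I_\psi(0,b;x)<\infty$ or $=\infty$.
\end{enumerate}
\end{thm}

\begin{thm}\label{thm:jump}
Suppose that Assumptions \ref{as:vol} and \ref{as:jump} hold. Let $\psi$ be admissible near infinity, with $N(t,\psi(t))=o(\log t)$. Then \eqref{eq:main} holds for all sufficiently large $a$, and the test in Theorem \ref{thm:diff}{\rm (ii)} holds.
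\end{thm}

The borderline of the test lies at $N(t,\psi(t))\asymp\log\log t$, well inside the range of Theorem \ref{thm:jump}. The test must involve the actual law of $X_t$, since multiplying the generator by a constant preserves the assumptions but changes the upper rate functions.

\subsection{Differential Harnack inequalities}
A bounded Borel function $u$ on $\R\times M$ is \emph{caloric} in an open set $U\subset M$ if
$$u(t,z)=E_z[u(t-\tau_{y,r},X_{\tau_{y,r}})]\quad(t\in\R,\ z\in B(y,r))$$
whenever $\overline{B(y,r)}\subset U$. Such functions form a vector space that is stable under convolution in time with finite signed measures.

\begin{thm}\label{thm:LY}
Suppose that Assumptions \ref{as:vol} and \ref{as:diff} hold.
\begin{enumerate}
\item[{\rm (i)}] There is $C_*\geq1$ such that, if $u$ is caloric and nonnegative in $B(x,r)$, then for every integer $n\geq1$,
$$\left(\partial_t+\frac{C_*}{\phi(r/n)}\right)^nu(\cdot,x)\geq0$$
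in the sense of distributions.
\item[{\rm (ii)}] The estimate \eqref{eq:intro} holds for all $t>0$ and $x,y\in M$.
\end{enumerate}
\end{thm}

\begin{rem}
Apply (i) to $u(t,z)=E_z[f(t-\tau_{x,r})]$ with $f\geq0$. It shows that, for each $n$, the exit time $\tau_{x,r}$ is distributed under $P_x$ as the sum of a Gamma variable of shape $n$ and rate $C_*/\phi(r/n)$ and an independent nonnegative variable. By (ii), $t^CP_tf(x)$ is nondecreasing in $t$ for every $f\geq0$, where $\{P_t\}$ is the semigroup of ${\bf M}$.
\end{rem}

Now let $G$ be a noncompact connected Lie group of polynomial volume growth. Let $Y_1,\dots,Y_k$ be left-invariant vector fields that generate its Lie algebra. Put $\nabla=(Y_1,\dots,Y_k)$, and let $\{P_t\}$ be the semigroup generated by $\sum_iY_i^2$.

\begin{thm}\label{thm:lie}
There is a constant $C$ such that for all $t>0$ and $f\in C_0^\infty(G)$,
\begin{gather}
|\nabla\log P_tf|^2\leq C\left(\partial_t\log P_tf+C/t\right)\quad(f\geq0,\ f\not\equiv0),\label{eq:ly}\\
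|\nabla P_tf|\leq CP_t|\nabla f|,\label{eq:be}\\
P_t(f^2\log f^2)-P_t(f^2)\log P_t(f^2)\leq CtP_t(|\nabla f|^2).\label{eq:lsi}
\end{gather}
\end{thm}

\section{Examples}\label{sec:ex}
\begin{exam}
Assumptions \ref{as:vol} and \ref{as:diff} hold with $\phi(r)=r^2$ for symmetric uniformly elliptic divergence form operators on $\R^d$ with measurable coefficients \cite{Ar}. They also hold on complete noncompact manifolds of nonnegative Ricci curvature \cite{LY}, and on the groups of Theorem \ref{thm:lie} \cite{SC,VSC}. For $\psi(t)=\sqrt t\,\rho(t)$ the integral is
$$\int\rho(t)^2P_x\left(d(X_t,x)\geq\sqrt t\,\rho(t)\right)\frac{\dd t}{t}.$$
For Brownian motion this gives \eqref{eq:kol}. On a Carnot group, dilation shows that the probability in the integrand equals $P_x(d(X_1,x)\geq\rho(t))$.
\end{exam}

\begin{exam}
Brownian motions on unbounded Sierpi\'nski gaskets and carpets, with the geodesic distance, satisfy the assumptions with $\phi(r)=r^\beta$, where $\beta>2$ is the walk dimension \cite{BP,BB}. The integral is
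$$\int\left(\frac{\psi(t)^\beta}{t}\right)^{1/(\beta-1)}P_x\left(d(X_t,x)\geq\psi(t)\right)\frac{\dd t}{t}.$$
Take $\psi(t)=\theta\,t^{1/\beta}(\log\log t)^{1-1/\beta}$. The constant in the law of the iterated logarithm is then the infimum of those $\theta$ for which the integral converges. Different exponents at small and large scales, as in \cite[Example 3.2]{S}, are also allowed.
\end{exam}

\begin{exam}
Consider a symmetric pure jump Dirichlet form on $\R^d$ with a measurable kernel
$$J(x,y)\asymp\min\left\{|x-y|^{-d-\gamma_1},|x-y|^{-d-\gamma_2}\right\},\qquad0<\gamma_1<2<\gamma_2.$$
The parabolic Harnack inequality and its consequences (H1)--(H3) hold, with a scale function comparable to $r^2$ for $r\geq1$ \cite{BKKL,CKW}. Hence Assumption \ref{as:jump} holds with $\phi(r)=r^2$ and $\delta=\gamma_2-2$. For these processes Theorem \ref{thm:jump} sharpens the laws of the iterated logarithm in \cite{SW19,BKKL} to an exact test.
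\end{exam}

\section{Exit time distributions}\label{sec:exit}
In this section and the next we treat the settings of Theorems \ref{thm:diff} and \ref{thm:jump} together. Put $\iota(r)=0$ in the diffusion case and $\iota(r)=r^{-\delta}$ in the jump case. In the jump case the radii in \eqref{eq:levy} and (H1)--(H3) are taken to be at least $1$. By the L\'evy system formula, for every stopping time $T$,
\begin{equation}\label{eq:levy}
P_y(\text{a jump of size at least }r\text{ occurs in }[0,T])\leq C\iota(r)E_y[T]/\phi(r).
\end{equation}
Define
$$N_t=N(t,\psi(t))\geq1,\qquad\sigma_t=t/N_t,\qquad\ell_t=\psi(t)/N_t,$$
so that $\phi(\ell_t)=\sigma_t$. In the jump case $N_t=o(\log t)$, and hence $\ell_t\geq t^{1/(2\beta)}$ for large $t$. Thus, for every fixed $K$,
\begin{equation}\label{eq:err}
\iota(\ell_t)\leq e^{-KN_t}
\end{equation}
and $\ell_t\geq K$ when $t$ is large. We use this for finitely many $K$, and in the jump case we consider only such $t$. In the diffusion case \eqref{eq:err} is trivial and $t$ is unrestricted.

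For the rest of this section fix $t$, and write $R=\psi(t)$, $N=N_t$, $\sigma=\sigma_t$ and $\ell=\ell_t$.

\begin{lem}\label{lem:basic}
The following hold for all $y\in M$.
\begin{enumerate}
\item[{\rm (i)}] For $\rho,v,L>0$,
$$P_y(\tau_{y,\rho}\leq v)\leq C\exp\left(\frac{v}{\phi(L)}-\frac{c\rho}{L}\right)+C\iota(L)\frac{v}{\phi(L)}.$$
\item[{\rm (ii)}] $P_y(\tau_{y,R/2}\leq t)\leq Ce^{-cN}$, and $P_y(d(X_v,y)\geq R)\geq e^{-C_1N}$ for $t/2\leq v\leq t$.
\item[{\rm (iii)}] For fixed $\theta,K>0$, $P_y(d(X_v,y)\leq\theta\ell)\geq c$ for $0\leq v\leq K\sigma$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Let $T_0=0$, and let $T_{k+1}$ be the first time after $T_k$ at which the process leaves $B(X_{T_k},L)$. By (H1), $E_y[e^{-T_k/\phi(L)}]\leq((1+e^{-\eta})/2)^k$. If $\tau_{y,\rho}\leq v$ and no jump of size at least $L$ occurs in $[0,v]$, then $T_{\lfloor\rho/(2L)\rfloor}\leq v$. Now use Markov's inequality and \eqref{eq:levy}.

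(ii) Take $L=K\ell$ in (i). The exponent is at most $N/K^2-cN/(2K)$, so the upper bound follows for large $K$ by \eqref{eq:err}. For the lower bound, divide a geodesic of length $2R$ starting at $y$ into $n=\lceil2N\rceil$ equal parts, with endpoints $y_0=y,\dots,y_n$. We have $d(y_i,y_{i+1})\leq\ell$ and $\ell/3\leq\phi^{-1}(v/n)\leq\ell$. By (H2) and doubling, from any point of $B(y_i,\ell/2)$ the process is in $B(y_{i+1},\ell/2)$ after time $v/n$ with probability at least $c$. The last ball lies outside $B(y,R)$.

(iii) Use (H1) if $v\leq\eta\phi(\theta\ell)$, and (H2) with doubling otherwise.
\end{proof}

Fix $x\in M$ and put $F_r(v)=P_x(\tau_{x,r}\leq v)$ for $v\in\R$. The next lemma shows that $F_R$ has a negative binomial convolution factor, up to an error that vanishes for diffusions.

\begin{lem}\label{lem:factor}
Let $n\geq1$ be an integer and let $nL\leq R$. Put $h=\phi(L/2)$ and $w_k=\binom{n+k-1}{k}c_0^k$. There is a bounded function $g\geq0$, vanishing on $(-\infty,0)$, such that
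$$\widetilde F(v)=\sum_{k\geq0}w_k\,g(v-kh)$$
satisfies $0\leq\widetilde F-F_R\leq C^n\iota(L)$ on $\R$.
\end{lem}

\begin{proof}
Define
$$u_0(v,y)=P_y(\tau_{x,R}\leq v),\qquad u_{i+1}(v,y)=u_i(v,y)-c_0u_i(v-h,y).$$
Each $u_i$ is caloric in $B(x,R)$, vanishes for $v<0$, and satisfies $|u_i|\leq2^i$. We claim that for $i\leq n$,
$$u_i(v,y)\geq-e_i:=-C_22^i\iota(L)\quad\text{if }d(x,y)\leq R-iL.$$
This is clear for $i=0$. Assume it for some $i<n$, let $d(x,y)\leq R-(i+1)L$, and put
$$\tau=\tau_{y,L/2},\qquad U(v)=E_y[(u_i+e_i)^+(v-\tau,X_\tau)].$$
Since $u_i+e_i\geq0$ on $\R\times B(y,L)$, \eqref{eq:levy} and (H1) give
$$0\leq U(v)-u_i(v,y)-e_i\leq2^iP_y(X_\tau\notin B(y,L))\leq C_22^i\iota(L)$$
for a suitable choice of $C_2$. By (H3), $U(v)\geq c_0U(v-h)$. Therefore $u_{i+1}(v,y)\geq-e_i-C_22^i\iota(L)=-e_{i+1}$, which proves the claim.

Inverting the recursion gives $F_R(v)=\sum_kw_ku_n(v-kh,x)$. Take $g=u_n(\cdot,x)^+$ and use $\sum_kw_k=(1-c_0)^{-n}$.
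\end{proof}

\begin{prop}\label{prop:reg}
We have
\begin{align}
F_R(t-v)&\leq Ce^{-cv/\sigma}F_R(t)\quad(v\geq0),\label{eq:R1}\\
F_R(t+\sigma)&\leq CF_R(t-\sigma/2).\label{eq:R2}
\end{align}
\end{prop}

\begin{proof}
We use the identity $w_k/w_{k-1}=c_0(n+k-1)/k$ and the bound $F_R(t/2)\geq e^{-C_1N}$ from Lemma \ref{lem:basic}(ii). In both applications of Lemma \ref{lem:factor} below, $n\leq CN$ and $L\asymp\ell$. Hence \eqref{eq:err} gives
\begin{equation}\label{eq:close}
0\leq\widetilde F-F_R\leq CF_R(t/2).
\end{equation}

For \eqref{eq:R1}, put $K=16/c_0$. If $N<K$ there is nothing to prove, because the left side vanishes for $v>t=N\sigma$. Otherwise take $n=\lfloor N/K\rfloor$ and $L=K\ell$. Then $h\asymp\sigma$ and $h\geq K^2\sigma/4$. For $s\leq t$, only indices $k\leq t/h\leq4N/K^2$ contribute to $\widetilde F(s)$. For these $k\geq1$,
$$w_k/w_{k-1}\geq c_0n/k\geq c_0K/8=2.$$
Thus $\widetilde F(s)\geq2\widetilde F(s-h)$ for $s\leq t$. With $j=\lfloor v/h\rfloor$ we obtain
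$$F_R(t-v)\leq\widetilde F(t-jh)\leq2^{-j}\widetilde F(t)\leq C2^{-j}F_R(t).$$

For \eqref{eq:R2}, take $n=\lfloor KN\rfloor$, $L=\ell/K$ and $j=\lfloor c_0n/4\rfloor$. Here $K\geq1$ is now chosen so large that $2^{-j}\leq Ce^{-C_1N}$. We have $w_k\geq2w_{k-1}$ for $1\leq k\leq2j$, and $w_k\leq5w_{k-1}$ for $k>j$. In particular $w_k\leq2^{-j}w_{k+j}$ for $k\leq j$. Splitting the sum at $j$, we get for every $s\in\R$,
$$\widetilde F(s)\leq5\widetilde F(s-h)+2^{-j}\widetilde F(s+jh)\leq5\widetilde F(s-h)+CF_R(t/2).$$
Since $h\asymp\sigma$, a bounded number of iterations leads from $t+\sigma$ to a time before $t-\sigma/2$. As $t-\sigma/2\geq t/2$, \eqref{eq:close} completes the proof.
\end{proof}

\section{Proof of Theorems \ref{thm:diff} and \ref{thm:jump}}\label{sec:test}
Write $\tau_r=\tau_{x,r}$ and
$$A_t=\{\tau_{\psi(t)}\leq t\},\qquad F(t)=P_x(A_t),\qquad G(t)=P_x(d(X_t,x)\geq\psi(t)).$$
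By Lemma \ref{lem:basic}(ii),
\begin{equation}\label{eq:FG}
e^{-C_1N_t}\leq G(t)\leq F(t)\leq Ce^{-cN_t}.
\end{equation}
Abbreviate $q=q_\psi(a,b;x)$ and $I=I_\psi(a,b;x)$. We prove
\begin{align}
q&\leq C(F(a)+I),\label{eq:up}\\
q&\geq I/(C+I).\label{eq:low}
\end{align}
Since $F(a)\leq q\leq1$, these imply \eqref{eq:main}.

\subsection{Proof of (\ref{eq:up})}
Put $t_0=a$ and $t_{k+1}=t_k+\sigma_{t_k}$ as long as $t_k\leq b$. There are finitely many steps. By the monotonicity of $\psi$ and \eqref{eq:R2},
$$q\leq\sum_{t_k\leq b}F_{\psi(t_k)}(t_{k+1})\leq C\sum_{t_k\leq b}F(t_k).$$
Fix $k\geq1$ with $t=t_k\leq b$, and use the notation $R,N,\sigma,\ell$ of Section \ref{sec:exit}. Since $t_k\leq2t_{k-1}$, \eqref{eq:N} gives $\sigma\leq4\sigma_{t_{k-1}}$. Hence
$$J_k:=[t-\sigma/4,\ t-\sigma/8]\subset[t_{k-1},t_k].$$

Let $s\in J_k$. By admissibility, $\psi(s)\leq R(s/t)^\varepsilon\leq R-\varepsilon\ell/8$. By Proposition \ref{prop:reg}, $F_R(s)\geq cF(t)$ and $F_R(s-K\sigma)\leq Ce^{-cK}F(t)$. For a large fixed $K$ this gives
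$$P_x(s-K\sigma<\tau_R\leq s)\geq cF(t).$$
On this event, the strong Markov property and Lemma \ref{lem:basic}(iii) show that $d(X_s,X_{\tau_R})\leq\varepsilon\ell/8$ with conditional probability at least $c$. Hence $G(s)\geq cF(t)$.

It follows that $N_sG(s)\geq cNF(t)$. This is clear if $N_s\geq\theta N$, where $\theta>0$ is fixed. If $N_s<\theta N$ and $\theta$ is small enough, then \eqref{eq:FG} gives $G(s)\geq e^{-C_1\theta N}\geq cNF(t)$. Consequently
$$\int_{J_k}G(s)N_s\,\frac{\dd s}{s}\geq cF(t_k).$$
Summing over $k$ proves \eqref{eq:up}.

\subsection{Proof of (\ref{eq:low})}
We use the following correlation estimate.

\begin{lem}\label{lem:corr}
For $s\in[a,b]$,
$$\int_s^bP_x(A_s\cap A_t)N_t\,\frac{\dd t}{t}\leq CF(s)+F(s)\int_s^bF(t)N_t\,\frac{\dd t}{t}.$$
\end{lem}

\begin{proof}
For $t>s$ put $r=\psi(s)$, $R=\psi(t)$ and $u(v,y)=P_y(\tau_{x,R}\leq v)$. By the strong Markov property,
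\begin{equation}\label{eq:sm}
P_x(A_s\cap A_t)=E_x[u(t-\tau_r,X_{\tau_r});A_s].
\end{equation}

\emph{Times $t$ with $R\leq4r$.} Here $t\leq4^{1/\varepsilon}s$, and $N_t/t\leq16/\sigma_s$ by \eqref{eq:N}. Admissibility also gives
$$R-r\geq c\,r(t-s)/s=c\,\ell_s(t-s)/\sigma_s.$$
By \eqref{eq:levy}, the event $A_s\cap\{d(X_{\tau_r},x)>r+\ell_s\}$ has probability at most $CN_s\iota(\ell_s)$. On the rest of $A_s$, apply Lemma \ref{lem:basic}(i) with $\rho=R-r-\ell_s$ and $L=K\ell_s$. This yields
$$u(t-\tau_r,X_{\tau_r})\leq C\exp\left\{\frac{s-\tau_r}{K^2\sigma_s}+\left(\frac1{K^2}-\frac cK\right)\frac{t-s}{\sigma_s}\right\}+CN_s\iota(\ell_s),$$
where $c$ does not depend on $K$. The bound is trivial if $\rho\leq0$. For large $K$ the coefficient in parentheses is negative, and \eqref{eq:R1} at time $s$ gives
$$E_x\left[e^{(s-\tau_r)/(K^2\sigma_s)};A_s\right]\leq CF(s).$$
Thus
$$P_x(A_s\cap A_t)\leq CF(s)e^{-c(t-s)/\sigma_s}+CN_s\iota(\ell_s).$$
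These times contribute at most $CF(s)+CN_s^2\iota(\ell_s)$ to the integral. By \eqref{eq:err} and \eqref{eq:FG} this is at most $CF(s)$.

\emph{Times $t$ with $R>4r$.} Now $2r\leq\sqrt{rR}\leq R/2$. Since $\phi(r)\geq s$, \eqref{eq:levy} shows that $A_s\cap\{d(X_{\tau_r},x)>\sqrt{rR}\}$ has probability at most $C\iota(\sqrt{rR})$. If $d(y,x)\leq\sqrt{rR}$, then (H3) and Lemma \ref{lem:basic}(ii) give, respectively,
$$u(t,y)\leq F(t)+C(r/R)^{\alpha/2},\qquad u(t,y)\leq Ce^{-cN_t}.$$
We combine these bounds, and use $r/R\leq(s/t)^\varepsilon$ and the monotonicity of $u$ in time. Then \eqref{eq:sm} gives
$$P_x(A_s\cap A_t)\leq F(s)F(t)+CF(s)(s/t)^{\alpha\varepsilon/4}e^{-cN_t}+C\iota(\sqrt{rR}).$$
The second term contributes at most $CF(s)$ to the integral. The third occurs only in the jump case, where $R\geq ct^{1/\beta}$ and $N_t\leq\log t$. It therefore contributes at most $Cr^{-\delta/2}\leq C\iota(\ell_s)^{1/2}\leq CF(s)$.
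\end{proof}

Put $Z=\int_a^b{\bf 1}_{A_t}N_t\,\dd t/t$. Then $E_x[Z]\geq I$, and Lemma \ref{lem:corr} gives $E_x[Z^2]\leq CE_x[Z]+E_x[Z]^2$. By the Cauchy--Schwarz inequality,
$$q\geq P_x(Z>0)\geq\frac{E_x[Z]}{C+E_x[Z]}\geq\frac{I}{C+I}.$$

\subsection{The zero-one laws}
Paths are locally bounded and $\psi$ increases to infinity. Hence $A_t$ occurs for arbitrarily large $t$ if and only if $d(X_t,x)\geq\psi(t)$ for arbitrarily large $t$. For the nontrivial implication, evaluate the process at time $\tau_{\psi(t)}$. The same equivalence holds for arbitrarily small $t>0$.

If the integral diverges at infinity, letting $b\to\infty$ in \eqref{eq:low} shows that, for every large $a$, almost surely $A_t$ occurs for some $t\geq a$. If the integral converges, then $G(a_j)\to0$ along some sequence $a_j\to\infty$. By \eqref{eq:FG}, $N_{a_j}\to\infty$ and hence $F(a_j)\to0$. Then \eqref{eq:up} shows that $P_x(A_t\text{ for some }t\geq a_j)\to0$. This proves the test at infinity in both theorems.

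If the integral diverges at zero, let $a\to0$ in \eqref{eq:low}, for each $b$. If it converges, choose $a_j\to0$ with $F(a_j)\to0$ as before. Then \eqref{eq:up} gives
$$P_x(A_t\text{ for some }t\in(0,b])\leq CI_\psi(0,b;x),$$
which tends to zero with $b$. This proves Theorem \ref{thm:diff}(iii). \qed

\section{Proof of Theorem \ref{thm:LY}}\label{sec:LY}
For a finite measure $\Pi$ on $[0,\infty)$, write $T_\Pi u(t,z)=\int u(t-s,z)\,\Pi(\dd s)$. These operators commute, are bounded in the uniform norm, and preserve caloric functions.

\subsection{Proof of (i)}
\begin{lem}\label{lem:one}
Let $h>0$, and let $\Pi$ be a measure on $[h,\infty)$ with $\int c_0^{-s/h}\,\Pi(\dd s)\leq1$. If $u$ is caloric and nonnegative in $B(y,2\phi^{-1}(h))$, then $e^{-T_\Pi}u(\cdot,y)\geq0$.
\end{lem}

\begin{proof}
Paths are continuous, so (H3) applies to $u^+$ on the ball of radius $\phi^{-1}(h)$. It gives $u(t,y)\geq c_0u(t-s,y)$ for $s\in[h,2h]$. Every $s\geq h$ is a sum of $\lfloor s/h\rfloor$ numbers in this interval. Hence $u(t-s,y)\leq c_0^{-s/h}u(t,y)$ for all $s\geq h$, and so $(u-T_\Pi u)(\cdot,y)\geq0$. The mass of $\Pi$ is at most $c_0<1$, and
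$$e^{-\xi}=(1-\xi)\sum_{k\geq0}d_k\xi^k,\qquad d_k=\sum_{i=0}^k\frac{(-1)^i}{i!}\in[0,1].$$
Substituting $T_\Pi$ for $\xi$ proves the lemma.
\end{proof}

Applying this lemma at all small scales yields the case $n=1$.

\begin{lem}\label{lem:first}
There is $C_*\geq1$ such that $(\partial_t+C_*/\phi(\rho))u(\cdot,y)\geq0$ whenever $u$ is caloric and nonnegative in $B(y,\rho)$.
\end{lem}

\begin{proof}
Put $k=\lceil c_0^{-2}\rceil$ and fix $K>2k/(1-2^{-1/\beta})$. Define
$$h=\phi(\rho/K),\qquad h_j=2^{-j}h,\qquad\lambda=(1+\log(1/c_0))/h.$$
Let $\Lambda(\dd s)=e^{-\lambda s}\,\dd s/s$. Denote by $\Lambda_0$ its restriction to $[h,\infty)$, and by $\Lambda_j$ its restriction to $[h_j,2h_j)$ for $j\geq1$. Then
$$\int c_0^{-s/h}\,\Lambda_0(\dd s)=\int_1^\infty e^{-v}\frac{\dd v}{v}\leq1,\qquad\int c_0^{-s/h_j}\,\Lambda_j(\dd s)\leq k.$$
So $\Lambda_j/k$ satisfies the hypothesis of Lemma \ref{lem:one} at scale $h_j$, for every $j\geq0$.

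Apply that lemma $k$ times for each $j=0,\dots,J$. An application at scale $h_j$ produces a caloric function that is nonnegative on a ball whose radius is smaller by $2\phi^{-1}(h_j)$. The total loss is at most
$$2k\sum_{j\geq0}2^{-j/\beta}\phi^{-1}(h)<\rho.$$
Writing $\Lambda^J=\sum_{j\leq J}\Lambda_j$, we conclude that $w_J:=\exp(-T_{\Lambda^J})u(\cdot,y)\geq0$.

Let $\mu_J$ and $\mu_J'$ be the laws at time one of the driftless subordinators with L\'evy measures $\Lambda^J$ and $\Lambda-\Lambda^J$. The first is compound Poisson, so $u(\cdot,y)$ is a positive multiple of $\mu_J*w_J$. Since
$$\int(1-e^{-\xi s})\,\Lambda(\dd s)=\log(1+\xi/\lambda),$$
the convolution $\mu_J*\mu_J'$ is the exponential law with rate $\lambda$. Thus $(\partial_t+\lambda)(\mu_J'*u(\cdot,y))$ is a positive multiple of $w_J$, and is nonnegative. As $J\to\infty$, $\mu_J'$ converges weakly to the unit mass at zero. Hence $(\partial_t+\lambda)u(\cdot,y)\geq0$. Finally, $\lambda\leq C_*/\phi(\rho)$ for a suitable $C_*$, and $u(\cdot,y)\geq0$.
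\end{proof}

To prove (i), we may convolve $u$ in time with a nonnegative test function. All its time derivatives are then bounded caloric functions. Put $\lambda=C_*/\phi(r/n)$. By Lemma \ref{lem:first} and induction on $i=1,\dots,n$, the function $(\partial_t+\lambda)^iu$ is nonnegative at every $y$ with $d(x,y)\leq r-ir/n$. Take $i=n$. \qed

\subsection{Proof of (ii)}
Put $D=d(x,y)$ and $N=N(t,D)$. Suppose first that $N\leq64C_*$, so that $D\leq C\phi^{-1}(t)$. By the spectral theorem and \eqref{eq:hk},
$$t|\partial_tp(t,x,y)|\leq C\sqrt{p(t/2,x,x)\,p(t/2,y,y)}\leq Cp(t,x,y).$$
This gives \eqref{eq:intro} in this range.

Now let $N>64C_*$ and $U=B(x,D/2)$. Set $u(s,z)=p(s,z,y)$ for $s>0$ and $z\in U$, and $u=0$ elsewhere. This function is bounded by \eqref{eq:hk}. It is caloric in $U$: apply the strong Markov property to $P_sf$, where $f$ is supported near $y$, and let $f$ approximate the point mass at $y$ by bounded convergence. Take
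$$n=\lfloor N/(16C_*)\rfloor\geq4,\qquad\lambda=C_*/\phi(D/(2n)).$$
Since $\phi(D/(2n))\geq(N/(2n))^2\,t/N$, we have $\lambda t\leq4C_*n^2/N\leq n/4$.

By (i), the continuous function $H(s)=e^{\lambda s}u(s,x)$ has a nonnegative $n$th distributional derivative. It also vanishes for $s\leq0$. Hence
$$H(s)=\int_{[0,s)}(s-v)^{n-1}\,\nu(\dd v)$$
for a positive measure $\nu$. Let $\langle\cdot\rangle$ denote the average with respect to $(t-v)^{n-1}\nu(\dd v)/H(t)$ on $[0,t)$, and put $\xi=t/(t-v)\geq1$. Then
\begin{equation}\label{eq:xi}
t\,\partial_t\log p(t,x,y)=(n-1)\langle\xi\rangle-\lambda t.
\end{equation}
The right side is at least $n-1-n/4\geq n/2\geq cN$. On the other hand, Jensen's inequality and \eqref{eq:hk} give
$$\langle\xi\rangle^{n-1}\leq\langle(1+\xi)^{n-1}\rangle\leq\frac{H(2t)}{H(t)}\leq Ce^{n/4+CN}\leq C^{n-1}.$$
So $\langle\xi\rangle\leq C$, and \eqref{eq:xi} is at most $CN$. \qed

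\appendix
\section{Proof of Theorem \ref{thm:lie}}\label{sec:lie}
Equip $G$ with Haar measure and the Carnot--Carath\'eodory distance. We use three known facts \cite{SC,VSC,SCb}. First, Assumptions \ref{as:vol} and \ref{as:diff} hold with $\phi(r)=r^2$. Second,
\begin{equation}\label{eq:grad}
|\nabla_yp(s,z,y)|\leq\frac{Ce^{-cd(z,y)^2/s}}{\sqrt s\,V(z,\sqrt s)}.
\end{equation}
Third, if $f_B$ is the mean of $f$ over $B=B(x,r)$, then
\begin{equation}\label{eq:poin}
\int_B|f-f_B|\,\dd m\leq Cr\int_{B(x,3r)}|\nabla f|\,\dd m.
\end{equation}

Fix $t$ and $x$, and write $p=p(t,x,y)$ and $\omega=(1+d(x,y)^2/t)^{1/2}$. Theorem \ref{thm:LY}(ii) says that
\begin{equation}\label{eq:om}
(c\omega^2-C)p\leq t\,\partial_tp\leq C\omega^2p.
\end{equation}
By \eqref{eq:grad} and \eqref{eq:hk}, there is $K>1$ with $|\nabla_yp(s,z,y)|\leq Cs^{-1/2}p(Ks,z,y)$. Take $s=t/(2\omega^2)$. The semigroup property gives
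$$|\nabla_yp|\leq Cs^{-1/2}p(t+(K-1)s,x,y).$$
Integrating the upper bound in \eqref{eq:intro} over $[t,t+(K-1)s]$ shows that the last heat kernel is at most $Cp$. By symmetry,
\begin{equation}\label{eq:loggrad}
|\nabla_xp|+|\nabla_yp|\leq Ct^{-1/2}\omega p.
\end{equation}

\subsection{Derivation of (\ref{eq:ly})}
Let $u=P_tf(x)$ with $f\geq0$. By the Cauchy--Schwarz inequality, \eqref{eq:loggrad} and \eqref{eq:om},
$$|\nabla u|^2\leq\frac{Cu}{t}\int\omega^2pf\,\dd m\leq Cu\left(\partial_tu+Cu/t\right).$$

\subsection{Derivation of (\ref{eq:be}) and (\ref{eq:lsi})}
We follow the route through weighted inequalities used in \cite{BBBC,El,HZ}, with \eqref{eq:om} and \eqref{eq:loggrad} in place of explicit formulas for the kernel. All integrals are in the variable $y$.

Let $a\in\R$ and $g=|f-a|$. The function $g/\omega$ is bounded and Lipschitz, and $|\nabla\omega|\leq t^{-1/2}$ almost everywhere. We integrate by parts, which the Gaussian bounds permit, and obtain
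\begin{align*}
\int\frac g\omega(c\omega^2-C)p\,\dd m&\leq t\int\frac g\omega\,\partial_tp\,\dd m=-t\int\nabla\left(\frac g\omega\right)\cdot\nabla_yp\,\dd m\\
&\leq C\sqrt t\int|\nabla f|\,p\,\dd m+C\int\frac g\omega\,p\,\dd m.
\end{align*}
Where $\omega$ is large, the terms containing $g/\omega$ are absorbed by $c\int g\omega p\,\dd m$. So, for $B=B(x,K\sqrt t)$ with $K$ large and independent of $a$,
$$\int g\omega p\,\dd m\leq C\sqrt t\,P_t|\nabla f|(x)+C\int_Bgp\,\dd m.$$
Choose $a=f_B$. Since $p\asymp1/V(x,\sqrt t)$ on $B(x,3K\sqrt t)$, \eqref{eq:poin} bounds the last term by $C\sqrt t\,P_t|\nabla f|(x)$. Using $P_t1=1$ and \eqref{eq:loggrad}, we conclude that
$$|\nabla P_tf(x)|=\left|\int(f-a)\nabla_xp\,\dd m\right|\leq\frac C{\sqrt t}\int g\omega p\,\dd m\leq CP_t|\nabla f|(x).$$
This is \eqref{eq:be}.

Finally, we use the standard interpolation argument (see \cite{BBBC}). Let $\kappa>0$ and $v=f^2+\kappa$. By \eqref{eq:be} and the Cauchy--Schwarz inequality,
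\begin{align*}
P_t(v\log v)-P_tv\log P_tv&=\int_0^tP_s\left(\frac{|\nabla P_{t-s}v|^2}{P_{t-s}v}\right)\dd s\\
&\leq CtP_t\left(\frac{|\nabla v|^2}v\right)\leq4CtP_t(|\nabla f|^2).
\end{align*}
Letting $\kappa\to0$ gives \eqref{eq:lsi}. \qed

\end{document}
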